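\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\chat}{\widehat{c}}
\newcommand{\diml}{\dim_{\mathrm{l}}}
\newcommand{\dimr}{\dim_{\mathrm{r}}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hmf}{hmf}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
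\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Orbifold equivalence \\ and periods of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two Landau-Ginzburg potentials are orbifold equivalent if they are connected by a defect with invertible quantum dimensions. The known obstructions are the central charge and the parity of the number of variables. To every isolated hypersurface singularity~$W$ we attach a finer invariant~$T_W$, an indecomposable summand of its period matrix. We prove that~$T_W$ and the parity form a complete invariant for all plane curve singularities, for quasi-homogeneous potentials of corank at most~4 and central charge $\chat\leqslant 2$, and for invertible polynomials in any number of variables, where a finite arithmetic test results. The last case and the value $\chat=2$ use recently proved cases of the Hodge conjecture. For general quasi-homogeneous potentials completeness is conditional on that conjecture. In particular, two smooth plane cubics are orbifold equivalent precisely if they are isogenous, and a polynomial need not be equivalent to its Berglund-H\"ubsch transpose.
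\end{abstract}

\tableofcontents

\section{Introduction and summary}

A two-dimensional field theory can be orbifolded without any symmetry group at hand. By a theorem of Carqueville and Runkel \cite[Thm.\,4.8]{CR}, one defect $X:a\to b$ with invertible right quantum dimension suffices to present the theory~$b$ as a generalised orbifold of~$a$. For Landau-Ginzburg models with potentials $W(x_1,\dots,x_n)$ and $V(y_1,\dots,y_m)$ such a defect is a matrix factorisation of $V-W$, and it yields an equivalence $\hmf(V)^\omega\cong\operatorname{mod}(X^\dagger\otimes X)$. If both quantum dimensions of some~$X$ are invertible, $V$ and~$W$ are called \textsl{orbifold equivalent}, $V\sim W$. The theorem does not say when~$X$ exists. That is the question studied here.

An informal argument suggests where to look. The integrals $\int_\Gamma \mathrm e^{-W/z}\omega$ pair bulk states~$\omega$ with a lattice of cycles~$\Gamma$. A defect should act on states and on cycles, compatibly with this pairing, and its quantum dimension is the image of the vacuum state $\rd x=\rd x_1\cdots \rd x_n$. If this image is invertible, the vacuum periods of~$V$ should be rational linear combinations of those of~$W$, up to a common factor. For $x_1^3+x_2^4$ and $y_1^{12}+y_2^2$ the vacuum periods are multiples of
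\be
\Gamma(\tfrac13)\,\Gamma(\tfrac14)\,z^{7/12}\quad\text{and}\quad\Gamma(\tfrac1{12})\,\Gamma(\tfrac12)\,z^{7/12}\,.
\ee
The central charge records the exponent of~$z$. We will see that the missing information lies in the rational structure behind the coefficients.

\medskip

To our knowledge only two obstructions have been established: $m-n$ must be even, and a graded equivalence preserves the central charge~$\chat$ \cite[Prop.\,6.4]{CR}. Existence has been shown by explicit matrices for the A- and D-series \cite[Thm.\,7.6]{CR}, for all simple singularities \cite{CRCR} and for the exceptional unimodal ones \cite{NRC,RW}, and geometrically for pairs related by the McKay correspondence \cite{Io}. Recknagel and Weinreb \cite[Sect.\,2.1]{RW} ask for a criterion that can be read off from the potentials.

In Section~\ref{sec:modules} we regard the periods of an arbitrary isolated singularity~$W$ as an object in a Krull-Schmidt category. Exactly one indecomposable summand carries the leading asymptotics of the vacuum. We call it the \textsl{principal summand}~$T_W$. Our central result (Theorems~\ref{thm:necessary} and~\ref{thm:main}) concerns the statement
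\be\label{eq:main}
V\sim W\quad\Longleftrightarrow\quad m\equiv n \bmod 2\ \text{ and }\ T_V\cong T_W\,.
\ee
We prove ``$\Rightarrow$'' for all potentials, and ``$\Leftarrow$'' in each of the following cases:
\begin{enumerate}
\item the coranks of~$V$ and~$W$ add up to at most~4, which covers all plane curve singularities, quasi-homogeneous or not;
\item $V$ and~$W$ are quasi-homogeneous of corank at most~4, with $\chat\leqslant2$;
\item $V$ and~$W$ are invertible polynomials, in any number of variables.
\end{enumerate}
Case~(iii) and the boundary value $\chat=2$ in~(ii) use the Hodge conjecture for CM abelian varieties and for products of K3 surfaces, proved in the preprints \cite{OA1,OA2}. Everything else rests on older results. We do not prove~\eqref{eq:main} in general. For all quasi-homogeneous potentials we deduce it from the Hodge conjecture, and Remark~\ref{rem:exact} identifies the algebraic cycle that is needed.

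For quasi-homogeneous potentials we also show unconditionally that invertibility of one quantum dimension implies that of the other, and that graded and ungraded orbifold equivalence coincide. The latter settles a point left open for simple singularities in \cite[Rem.\,1.8]{CRCR}.

\medskip

Section~\ref{sec:examples} contains applications. For invertible polynomials~\eqref{eq:main} becomes a comparison of finitely many sums of fractional parts (Theorem~\ref{thm:invertible}). This recovers the ADE classification, and it gives the equivalence $\mathrm Q_{17}\sim\mathrm W_{17}$ left open in \cite{RW}. It also shows that the central charge is not a complete invariant, even for Berglund-H\"ubsch transposes. For plane cubics we prove the isogeny criterion predicted in \cite[Sect.\,1.1]{CRCR}.

The link between matrix factorisations and Hodge theory on which we build is due to others. Topological Chern classes of matrix factorisations appear in the work of Buchweitz and van Straten \cite{BvS}. Efimov \cite{Ef} and Shklyarov \cite{Sh} relate cyclic homology to vanishing cycles and higher residue pairings. Ballard, Favero and Katzarkov \cite{BFK} and Brown and Walker \cite{BW} connect matrix factorisations with the Hodge conjecture for projective hypersurfaces. We give direct proofs of the versions we need.

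\section{Background}

This section fixes notation for defects and collects the facts about periods that we use.

\subsection{Defects and quantum dimensions}

A \textsl{potential} is a germ $W\in\cO=\C\{x_1,\dots,x_n\}$, $n\geqslant1$, with $W(0)=0$ and an isolated critical point at the origin. Its \textsl{corank} is the corank of its Hessian there. It is \textsl{quasi-homogeneous} if it is a polynomial of degree~1 for positive rational weights~$q_i$. Matrix factorisations have finite rank over~$\cO$. If~$W$ is a polynomial with no other critical point, they form the category $\hmf(\C[x],W)^\omega$ used in \cite{CR}; see \cite{Dy} for the passage to power series. Graded matrix factorisations are understood to be polynomial.

The space $\Omega_W=\Omega^n/\rd W\wedge\Omega^{n-1}$ is a free module of rank one over the Jacobi ring, and it carries the nondegenerate residue pairing. For a matrix factorisation~$X$ of a potential~$F$ in~$N$ variables we set
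\be
\ch(X)=\str(\partial_1d_X\cdots\partial_Nd_X)\,\rd x_1\cdots\rd x_N\in\Omega_F\,.
\ee
This vanishes if~$N$ is odd. For $F=V(y)-W(x)$ we have $\Omega_F=\Omega_V\otimes\Omega_W$, so the residue pairing turns $\ch(X)$ into a map $\cD(X):\Omega_W\to\Omega_V$, with adjoint $\cD(X)^*$. By \cite{CM} and \cite[Thm.\,6.1]{CR},
\be\label{eq:qdim}
\cD(X)(\rd x)=\pm\dimr(X)\,\rd y\,,\quad \cD(X)^*(\rd y)=\pm\diml(X)\,\rd x\,,\quad \cD(I_W)=\pm1\,,
\ee
where $I_W$ is the unit defect. A quantum dimension is invertible if and only if it does not vanish at the origin. The factorisation $(X,\mathrm i\,d_X)$ of $W-V$ has the same quantum dimensions as~$X$, up to sign and with left and right exchanged.

\subsection{Periods}

Let $H_W$ be the reduced rational cohomology in degree $n-1$ of the Milnor fibre $\{W=t\}$, $0<t\ll1$, and let $H_W^{\mathrm{inv}}$ be its monodromy invariant part. For $\omega\in\Omega^n$ the class of the Gelfand-Leray form has a convergent expansion
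\[
[\omega/\rd W]=\sum_{\alpha>0,\,k} v_{\alpha,k}\,t^{\alpha-1}(\log t)^k\,,\qquad v_{\alpha,k}\in H_W\otimes\C\,.
\]
Taking the Laplace transform term by term, we define
\be
\Pi(\omega)=z^{-n/2}\sum_{\alpha,k}v_{\alpha,k}\,\partial_\alpha^k\big(\Gamma(\alpha)z^\alpha\big)\in H_W\otimes_\Q\cN\,,\qquad \cN=\bigcup_{l\geqslant1}\C(\!(z^{1/l})\!)[\log z]\,.
\ee
Up to the prefactor this is the asymptotic expansion of $\int\mathrm e^{-W/z}\omega$. The \textsl{order} of an element of $H_W\otimes\cN$ is the least exponent of~$z$ that occurs in it. Let $R\subset\cN$ be the discrete valuation ring of series $\sum_{k\geqslant0}c_kz^k$ for which $\sum c_kt^k/k!$ converges. The \textsl{Brieskorn lattice} is $L_W=\Pi(\Omega^n)$.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item (\cite[Part\,III]{AGV}, \cite{SS}) $L_W$ is a free $R$-module, and any $R$-basis of it is an $\cN$-basis of $H_W\otimes\cN$. We have $\Pi(\rd W\wedge\eta)=z\,\Pi(\rd\eta)$, and~$\Pi$ induces $\Omega_W\cong L_W/zL_W$. For $n\geqslant2$ the kernel of~$\Pi$ is $\rd W\wedge\rd\Omega^{n-2}$.
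\item (Thom-Sebastiani, \cite[Sect.\,8]{SS}) For potentials in disjoint sets of variables there is an isomorphism $H_{V+W}\cong H_V\otimes H_W$ under which $\Pi(\omega\wedge\omega')=\Pi(\omega)\otimes\Pi(\omega')$. Hence $L_{V+W}=L_V\otimes_RL_W$.
\item (\cite[Rem.\,3.11]{SaM}, \cite[Sect.\,1]{JKSY}) There is $a_W\in\Q$ such that $\ord\Pi(\omega)=a_W$ if $\omega(0)\neq0$, and $\ord\Pi(\omega)>a_W$ otherwise.
\item (\cite{St}) Let~$W$ be quasi-homogeneous, and let $\cF_\alpha\subset H_W\otimes\C$ consist of the classes $[\omega/\rd W]$ on $\{W=1\}$ with~$\omega$ homogeneous of degree~$\alpha$, where $\rd x_i$ has degree~$q_i$. In the mixed Hodge structure of $\{W=1\}$, the part $H_W^{\mathrm{inv}}$ is pure of weight~$n$ and its monodromy stable complement is pure of weight $n-1$. The space~$\cF_\alpha$ is the step $\mathsf F^{\lfloor n-\alpha\rfloor}$ of the Hodge filtration on the monodromy eigenspace belonging to $\alpha\bmod\Z$. In particular that eigenspace equals $\cF_\alpha\oplus\overline{\cF_{n-1-\alpha}}$.
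\end{enumerate}
\end{theorem}

The number $a_W+n/2$ is the minimal spectral number of~$W$. We define the \textsl{central charge} of any potential to be $\chat_W=-2a_W$. In the quasi-homogeneous case a form of degree~$\alpha$ has $\Pi(\omega)=\Gamma(\alpha)z^{\alpha-n/2}[\omega/\rd W]$. Thus $\chat_W=\sum_i(1-2q_i)$ as usual, and for $v\in H_W\otimes\C$ we have
\be\label{eq:graded}
z^{\alpha-n/2}v\in L_W\quad\Longleftrightarrow\quad v\in\cF_\alpha\,.
\ee

\section{Period modules}\label{sec:modules}

We now define~$T_W$ and show that defects act on periods. This will give the implication ``$\Rightarrow$'' in~\eqref{eq:main}.

\subsection{Definition of the principal summand}

\begin{definition}
A \textsl{period module} is a pair $(H,L)$, where~$H$ is a finite-dimensional $\Q$-vector space and $L\subset H\otimes\cN$ is the $R$-span of an $\cN$-basis. A morphism $(H,L)\to(H',L')$ is a $\Q$-linear map $H\to H'$ whose $\cN$-linear extension sends~$L$ into~$L'$. We write $P_W=(H_W,L_W)$.
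\end{definition}

Morphism spaces are finite-dimensional over~$\Q$. An idempotent~$e$ splits $(H,L)$ into $(eH,eL)$ and its complement, since summands of free $R$-modules are free. Hence the Krull-Schmidt theorem holds, and every endomorphism of an indecomposable object is nilpotent or invertible.

Let $L_W^+\subset L_W$ consist of the elements of order greater than~$a_W$. By Theorem~\ref{thm:classical}(iii) the quotient $L_W/L_W^+$ is a line. So in any decomposition of~$P_W$ into indecomposables, exactly one summand has an element of order~$a_W$ in its lattice. This property is preserved by isomorphisms, so the summand is unique up to isomorphism.

\begin{definition}
This summand is the \textsl{principal summand}~$T_W$ of~$W$.
\end{definition}

A morphism $\phi:P_W\to P_V$ induces $\bar\phi:\Omega_W\to\Omega_V$ by reduction modulo~$z$. We call~$\phi$ \textsl{dominant} if $\bar\phi(\rd x)$ generates~$\Omega_V$. Equivalently, $\ord\phi\Pi(\rd x)=a_V$.

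\begin{lemma}\label{lem:dominant}
$T_V\cong T_W$ if and only if there are dominant morphisms $P_W\to P_V$ and $P_V\to P_W$.
\end{lemma}

\begin{proof}
Morphisms do not decrease the order. So dominant morphisms $\phi,\psi$ in both directions force $a_V=a_W$, and they induce isomorphisms between the lines $L_W/L_W^+$ and $L_V/L_V^+$. Their components $\phi_0:T_W\to T_V$ and $\psi_0:T_V\to T_W$ induce the same maps on these lines. Thus $\psi_0\phi_0$ and $\phi_0\psi_0$ are not nilpotent, and hence they are invertible.

Conversely, an isomorphism $T_W\cong T_V$ gives $a_V=a_W$ and identifies the two lines. Extended by zero, it and its inverse are dominant.
\end{proof}

\subsection{Morphisms from defects}

Let~$F$ be a potential in $N=2p$ variables. We write
\be
\Hdg(F)=H_F\cap L_F
\ee
for the rational classes which, viewed as constant series, lie in the Brieskorn lattice. The image of $\xi\in\Hdg(F)$ in~$\Omega_F$ is denoted~$\bar\xi$. Note that $\xi=\Pi(\omega)$ means $[\omega/\rd F]=t^{p-1}\xi/(p-1)!$. The right-hand side is single-valued in~$t$, so $\xi\in H_F^{\mathrm{inv}}$.

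Let~$X$ be a matrix factorisation of~$F$ with $d_X=(\begin{smallmatrix}0&A\\B&0\end{smallmatrix})$, and put $\theta=A^{-1}\rd A$ on $\{F\neq0\}$. The form $(2\pi\mathrm i)^{-p}\tr\theta^{2p-1}$ is pulled back from a closed form with rational periods on the general linear group. It therefore defines a class $\xi_X\in H_F$.

\begin{lemma}\label{lem:chern}
$\xi_X\in\Hdg(F)$, and $\bar\xi_X=c_p\ch(X)$ for a nonzero constant~$c_p$.
\end{lemma}

\begin{proof}
From $B=FA^{-1}$ we get $\rd B\,\rd A=\rd F\,\theta-F\theta^2$. Since $\tr\theta^{2p}=0$, the holomorphic form $\omega_X=\tr\big((\rd B\,\rd A)^p\big)$ satisfies
\be
\omega_X=p\,(-F)^{p-1}\,\rd F\wedge\tr\theta^{2p-1}\,.
\ee
Hence $\Pi(\omega_X)=(-1)^{p-1}p!\,(2\pi\mathrm i)^p\,\xi_X$.

Put $\lambda_i=\partial_id_X$. Then $-2\omega_X=\str\big((\sum_i\lambda_i\,\rd x_i)^N\big)$. It remains to see that $\str(\lambda_1\cdots\lambda_N)$ is antisymmetric in its factors modulo the Jacobian ideal, which is known from \cite{PV} and can be checked as follows.

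With graded commutators we have $[d_X,\lambda_i]=\partial_iF$. So if~$\lambda_S$ is a product of the~$\lambda_s$ for~$s$ in a set~$S$, then $\str([d_X,\Phi]\lambda_S)$ lies in the ideal $J_S=(\partial_sF)_{s\in S}$ for every~$\Phi$. Take $\Phi=\lambda_i$ with $i\notin S$. As the $\partial_iF$ form a regular sequence, we find $\str\lambda_S\in J_S$ for every proper subset~$S$. Antisymmetry now follows from cyclicity of the supertrace and
\[
\lambda_i\lambda_j+\lambda_j\lambda_i=\partial_i\partial_jF-[d_X,\partial_i\partial_jd_X]\,.\qedhere
\]
\end{proof}

Applied to the unit defect, the lemma gives the duality that turns classes into morphisms.

\begin{proposition}\label{prop:hom}
Let $m+n$ be even. There is an isomorphism
\[
\Hdg(V-W)\longrightarrow\Hom(P_W,P_V)\,,\qquad\xi\longmapsto\phi_\xi\,,
\]
such that $\bar\phi_\xi$ is a fixed nonzero multiple of the map $\Omega_W\to\Omega_V$ obtained from~$\bar\xi$ via the residue pairing. In particular, $\phi_{\xi_X}$ is dominant if and only if $\dimr(X)$ is invertible.
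\end{proposition}

\begin{proof}
For a potential~$U$ let~$\Theta_U$ be the matrix which expresses an $R$-basis of~$L_U$ in a basis of~$H_U$. It is invertible over~$\cN$. View $\delta=\xi_{I_W}\in H_W\otimes H_{-W}$ as a rational matrix. By Lemma~\ref{lem:chern} and Theorem~\ref{thm:classical}(ii),
\[
\delta=\Theta_W\,C\,\Theta_{-W}^{\mathsf T}
\]
for a matrix~$C$ over~$R$, and $C(0)$ represents a nonzero multiple of $\ch(I_W)$. Since $\cD(I_W)=\pm1$, the matrix $C(0)$ is a nonzero multiple of the inverse Gram matrix of the residue pairing. So~$C$ is invertible over~$R$, and~$\delta$ is invertible.

For $\xi\in H_V\otimes H_{-W}$ write $\xi=\Theta_V\,C'\,\Theta_{-W}^{\mathsf T}$ with~$C'$ over~$\cN$, and set $\phi_\xi=\xi\delta^{-1}:H_W\to H_V$. Then
\[
\phi_\xi\Theta_W=\Theta_V\,C'C^{-1}\,.
\]
Thus~$\phi_\xi$ is a morphism if and only if~$C'$ has entries in~$R$, that is, if and only if $\xi\in\Hdg(V-W)$. In this case $\bar\phi_\xi=C'(0)C(0)^{-1}$, as claimed. The last assertion follows from Lemma~\ref{lem:chern} and~\eqref{eq:qdim}.
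\end{proof}

\begin{theorem}\label{thm:necessary}
For arbitrary potentials, $V\sim W$ implies $m\equiv n\bmod2$ and $T_V\cong T_W$.
\end{theorem}

\begin{proof}
Let~$X$ have invertible quantum dimensions. Then $\ch(X)\neq0$, so $m+n$ is even. By Proposition~\ref{prop:hom}, the factorisations~$X$ and $(X,\mathrm i\,d_X)$ give dominant morphisms in both directions. Now apply Lemma~\ref{lem:dominant}.
\end{proof}

In particular $\chat_V=\chat_W$, which extends \cite[Prop.\,6.4]{CR} to ungraded defects and to all isolated singularities. We also see that $\cD(X)$ and $\cD(X)^*$ map generators to generators. So the additional condition imposed in \cite[Def.\,2.1]{CRCR} to ensure transitivity holds automatically.

The theorem of \cite{CR} only asks for one invertible quantum dimension. In the quasi-homogeneous case this is no weaker.

\begin{proposition}\label{prop:onesided}
Let $V,W$ be quasi-homogeneous and let~$X$ be any matrix factorisation of $V-W$. If $\dimr(X)$ is invertible, then so is $\diml(X)$.
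\end{proposition}

\begin{proof}
Put $\alpha=\sum_iq_i$ for the weights of~$W$. Then $\Pi(\rd x)=z^{a_W}s_W$, where~$s_W$ spans~$\cF_\alpha$, and $\cF_{\alpha-1}=0$. By Theorem~\ref{thm:classical}(iv) the complex conjugate $\overline{s_W}$ lies in $\cF_{n-\alpha}$ but not in $\cF_{n-\alpha-1}$. By~\eqref{eq:graded}, $z^{-a_W}\overline{s_W}$ therefore represents a nonzero element $\varsigma_W\in\Omega_W$ of degree $n-\alpha$. This is the degree of the socle. The same holds for~$V$.

The morphism $\phi=\phi_{\xi_X}$ is dominant. Hence $a_V=a_W$ and $\phi(s_W)=c\,s_V$ with $c\neq0$. As~$\phi$ is rational, it commutes with complex conjugation, so $\bar\phi(\varsigma_W)$ is a nonzero multiple of~$\varsigma_V$. It follows that
\[
\big\langle\varsigma_W,\diml(X)\,\rd x\big\rangle=\pm\big\langle\cD(X)\varsigma_W,\rd y\big\rangle\neq0\,.
\]
The socle pairs to zero with forms that vanish at the origin, so $\diml(X)$ is invertible.
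\end{proof}

\section{Construction of defects}

To reverse Theorem~\ref{thm:necessary} we have to realise classes in $\Hdg(V-W)$ by matrix factorisations. We reduce this to the existence of cycles on $\{V=W\}$, and then find these cycles in several situations.

\subsection{Matrix factorisations from cycles}

\begin{definition}
A potential~$F$ in an even number of variables has \textsl{enough factorisations} if for every $\xi\in\Hdg(F)$ the element~$\bar\xi$ is a complex linear combination of classes $\ch(X)$.
\end{definition}

\begin{proposition}\label{prop:converse}
Let $m+n$ be even and suppose that $V-W$ and $W-V$ have enough factorisations. Then $T_V\cong T_W$ implies $V\sim W$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dominant} and Proposition~\ref{prop:hom}, some~$\phi_\xi$ is dominant. Dominance is the nonvanishing of a linear form on~$\bar\xi$. So this form is nonzero on some $\ch(X_1)$, and then $\dimr(X_1)$ is invertible. Exchanging~$V$ and~$W$, we obtain a factorisation~$X_2$ of $V-W$ with $\diml(X_2)$ invertible. If neither~$X_1$ nor~$X_2$ has both dimensions invertible, then $X_1\oplus X_2$ does.
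\end{proof}

\begin{lemma}\label{lem:stable}
Having enough factorisations is unaffected by changes of coordinates and by adding or removing two squares of new variables.
\end{lemma}

\begin{proof}
The first claim holds because $\ch(X)=c_p^{-1}\bar\xi_X$ is defined without coordinates. For the second, write the sum of the two squares as~$uv$. Here $\Pi(\rd u\,\rd v)$ is a nonzero constant, so $\Hdg(F+uv)=\Hdg(F)\otimes H_{uv}$. The images of the two sides agree up to a scalar under $\Omega_{F+uv}=\Omega_F\,\rd u\,\rd v$.

Let~$K$ be the rank-one factorisation $u\cdot v$. By Kn\"orrer periodicity \cite{Kn}, every factorisation of $F+uv$ is homotopy equivalent to some $X\otimes K$. Finally, $\ch(X\otimes K)=\pm\ch(X)\,\rd u\,\rd v$.
\end{proof}

For the rest of this subsection let $N=2p\geqslant4$. Let~$\BB$ be a small open ball around the origin and put $Y=F^{-1}(0)\cap\BB$. Poincar\'e duality, contractibility of~$\BB$ and the Wang sequence of the Milnor fibration give isomorphisms with rational coefficients
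\be\label{eq:wang}
H^{\mathrm{BM}}_{2p}(Y)\cong H^{2p}(\BB,\BB\setminus Y)\cong H^{2p-1}(\BB\setminus Y)\cong H_F^{\mathrm{inv}}\,.
\ee
So every $p$-dimensional analytic germ $Z\subset Y$ has a class $[Z]\in H_F^{\mathrm{inv}}$.

\begin{lemma}\label{lem:cycles}
\begin{enumerate}
\item Every class $[Z]$ is a rational multiple of some~$\xi_X$.
\item If~$F$ is quasi-homogeneous, every~$\xi_X$ is a rational multiple of $\xi_{X'}$ for a graded matrix factorisation~$X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$\cM$ be a finitely generated $\cO/(F)$-module. A finite free resolution of~$\cM$ over~$\cO$ is exact on $\BB\setminus Y$, so it defines a class in $K^0(\BB,\BB\setminus Y)$. Let $\gamma(\cM)\in H_F^{\mathrm{inv}}$ be the degree~$2p$ part of its Chern character. By \cite{AH}, $\gamma$ is additive on exact sequences and $\gamma(\cO_Z)=[Z]$.

For $\cM=\operatorname{coker}A$ with~$A$ part of a matrix factorisation~$X$, the class $\gamma(\cM)$ is the odd Chern character of~$A$. This is a fixed nonzero rational multiple of~$\xi_X$. In particular $\gamma(\cO/(F))=0$, because $(\rd F/F)^{2p-1}=0$. Thus taking a syzygy over $\cO/(F)$ only changes the sign of~$\gamma$. A high syzygy is the cokernel of a matrix factorisation \cite{Ei}, which can be chosen graded if~$\cM$ is. This proves~(i).

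For~(ii) it suffices to show $\gamma(\cM)=\gamma(\gr\cM)$, where~$\cM$ is filtered by weighted order. Lift a graded free resolution of $\gr\cM$ over $\C[x]$ to a filtered free resolution of~$\cM$. An entry $f$ of its differential has weighted order at least a prescribed degree~$e$, and its part of degree~$e$ is the corresponding entry for $\gr\cM$. Replace~$f$ by
\[
s^{-e}f(s^{q_1}x_1,\dots,s^{q_N}x_N)\,,\qquad 0\leqslant s\leqslant1\,.
\]
This is a homotopy of complexes, all exact on $\BB\setminus Y$, between the two resolutions.
\end{proof}

\subsection{Potentials of small corank}

The next result is a local form of the Lefschetz $(1,1)$-theorem. It needs no grading.

\begin{proposition}\label{prop:lefschetz}
A potential~$F$ of corank at most~4 in an even number of variables has enough factorisations.
\end{proposition}

\begin{proof}
By the splitting lemma and Lemma~\ref{lem:stable} we may assume $N=4$. Let $\xi=\Pi(\omega)\in\Hdg(F)$, so that $[\omega/\rd F]=t\xi$, and write $\omega=\rd\beta$. Then
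\[
\Pi(F\omega)=2z\xi=2\,\Pi(\rd F\wedge\beta)\,.
\]
By Theorem~\ref{thm:classical}(i) we can change~$\beta$ by an exact form to achieve $F\,\rd\beta=2\,\rd F\wedge\beta$. The form $2\beta/F^2$ is then closed on $\BB\setminus Y$. It restricts to $\omega/(t\,\rd F)$ on the Milnor fibre, so it represents~$\xi$.

Now $U=Y\setminus\{0\}$ is a smooth divisor in $\BB\setminus\{0\}$, and the residue is an isomorphism $H^3(\BB\setminus Y)\cong H^2(U)$. Let $\xi_U\in H^2(U;\Q)$ correspond to~$\xi$. The logarithmic de Rham complex with its Hodge filtration is filtered quasi-isomorphic to the meromorphic one with its pole order filtration \cite[3.1.11]{De}. Our closed 3-form has a pole of order at most~2, so it defines a class in the hypercohomology of $\Omega^{\geqslant2}(\log U)$. Its residue therefore comes from $\mathbb H^2(U,\Omega_U^{\geqslant1})$. Hence~$\xi_U$ maps to zero in $H^2(U,\cO_U)$.

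By the exponential sequence, a positive multiple of~$\xi_U$ is the first Chern class of a holomorphic line bundle on~$U$. As~$U$ is smooth of dimension~3, the direct image of this bundle on~$Y$ is coherent \cite{FG}. So after shrinking~$\BB$ the bundle has a nonzero section. Its divisor extends across the origin by the Remmert-Stein theorem. Thus~$\xi$ is a rational combination of classes~$[Z]$, and Lemmas~\ref{lem:cycles}(i) and~\ref{lem:chern} complete the proof.
\end{proof}

\subsection{Quasi-homogeneous potentials}

We use Jannsen's form of the Hodge conjecture for singular varieties \cite[Sect.\,7]{Ja}. For a complex variety~$Z$ let $\mathsf H_k(Z)$ be the part of lowest weight~$-k$ in $H_k^{\mathrm{BM}}(Z;\Q)$. It is a polarisable Hodge structure. Let us say that~$Z$ is \textsl{good} if for all~$j$ the Hodge classes in $\mathsf H_{2j}(Z)$ are rational combinations of classes of subvarieties. For smooth projective~$Z$ this is the usual Hodge conjecture.

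\begin{lemma}\label{lem:good}
If~$Z$ is good, then so are its open subsets, the product $Z\times\C^*$, and any variety of which~$Z$ is a finite unramified cover. A variety with a finite stratification into good varieties is good.
\end{lemma}

\begin{proof}
For closed $Z'\subset Z$ the sequence $\mathsf H_k(Z')\to\mathsf H_k(Z)\to\mathsf H_k(Z\setminus Z')\to0$ is exact for weight reasons. Hodge classes lift along surjections of polarisable Hodge structures, and cycles extend by taking closures. This gives the claims on open subsets and on stratifications. Push-forward along a finite unramified cover is surjective by transfer. Finally, $Z\times\C^*$ is open in $Z\times\C$, which is good by homotopy invariance.
\end{proof}

In particular the Hodge conjecture implies that all varieties are good, and all varieties of dimension at most~3 are good unconditionally.

\begin{proposition}\label{prop:goodenough}
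Let~$F$ be quasi-homogeneous in $N=2p\geqslant4$ variables. If the affine hypersurface $\{F=0\}$ is good, then~$F$ has enough factorisations.
\end{proposition}

\begin{proof}
In~\eqref{eq:wang} we may replace~$\BB$ by~$\C^N$ and the Milnor fibre by $\{F=1\}$. The isomorphisms then respect mixed Hodge structures, up to a Tate twist. By~\eqref{eq:graded} and Theorem~\ref{thm:classical}(iv), any $\xi\in\Hdg(F)$ is a rational class in $\cF_p=\mathsf F^p$ of the Hodge structure $H_F^{\mathrm{inv}}$ of weight~$2p$. So it is a Hodge class in $\mathsf H_{2p}(\{F=0\})$, and hence a combination of classes~$[Z]$. Apply Lemmas~\ref{lem:cycles}(i) and~\ref{lem:chern}.
\end{proof}

We will use two cases of the Hodge conjecture from 2026.

\begin{theorem}\label{thm:HC}
Every rational Hodge class is algebraic
\begin{enumerate}
\item on a complex abelian variety with complex multiplication (\cite{OA1}, see also the report \cite[Thm.\,2.1]{Mi});
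\item on a product of complex projective K3 surfaces (\cite{OA2}).
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:four}
Let $V,W$ be quasi-homogeneous potentials in four variables each, with $\chat_V,\chat_W\leqslant2$. Then $\{V=W\}\subset\C^8$ is good. Theorem~\ref{thm:HC}(ii) is needed only if $\chat_V=\chat_W=2$.
\end{proposition}

\begin{proof}
The weights of either potential satisfy $\sum q_i\geqslant1$. Let~$h$ be a common denominator of all weights, and let~$\C^*$ act with weights~$hq_i$. We treat the two strata $\{V=W\neq0\}$ and $\{V=0\}\times\{W=0\}$ separately.

Adjoining an $h$-th root of~$V$ gives the unramified cover $\{V=1\}\times\{W=1\}\times\C^*$ of the first stratum. The threefold $\{W=1\}$ is open in the hypersurface $\{W=s^h\}$ in $\mathbb P(hq_1,\dots,hq_4,1)$. This hypersurface is a smooth orbifold whose canonical bundle has negative degree $h-h\sum q_i-1$. So its coarse space is log Fano, and a resolution~$M_W$ is rationally connected \cite{Zh}.

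It follows that $H^1(M_W)=H^5(M_W)=0$ and that the even cohomology is algebraic. By \cite{BS}, $H^3(M_W)$ is the Gysin image of $H^1(\Delta_W)$ for a smooth projective, possibly disconnected, surface~$\Delta_W$. Hodge classes in $H^3(M_V)\otimes H^3(M_W)$ thus lift to $H^1(\Delta_V)\otimes H^1(\Delta_W)$, where they are divisor classes. So $M_V\times M_W$ is good, and by Lemma~\ref{lem:good} so is the first stratum.

Let $\Sigma_W$ be the minimal resolution of the surface $(\{W=0\}\setminus0)/\C^*$, which has quotient singularities. The link of~$W$ is simply connected, so $H^1(\Sigma_W)=0$. If $\sum q_i>1$, then $h^{2,0}(\Sigma_W)=\dim\cF_1=0$, so $H^2(\Sigma_W)$ is algebraic. If $\sum q_i=1$, the orbifold surface has trivial canonical bundle. Its singularities are then of du Val type, and~$\Sigma_W$ is a K3 surface. Hence $\Sigma_V\times\Sigma_W$ is good: by the Lefschetz $(1,1)$-theorem if one factor has $h^{2,0}=0$, and by Theorem~\ref{thm:HC}(ii) otherwise.

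Finally, $\{W=0\}$ is stratified by the origin and by products $S\times\C^*$, where~$S$ is either open in~$\Sigma_W$ or of dimension at most~1. So the second stratum is stratified by products of tori with open subsets of $\Sigma_V\times\Sigma_W$ and with varieties of dimension at most~3. It is good by Lemma~\ref{lem:good}.
\end{proof}

The following proof uses the inductive structure of Fermat varieties due to Shioda and Katsura \cite{SK}.

\begin{proposition}\label{prop:monomial}
Let $F\in\C[x_1,\dots,x_N]$ be a linear combination of monomials whose exponent vectors are linearly independent. Then $\{F=0\}$ is good.
\end{proposition}

\begin{proof}
Stratify~$\C^N$ by its coordinate tori. On each of them~$F$ is a combination of some number~$k$ of monomials with independent exponents. Complete these exponents to a rational basis. This yields an isogeny of tori, followed by a rescaling, which pulls~$F$ back to $u_1^d+\dots+u_k^d$ for some $d\geqslant3$. By Lemma~\ref{lem:good} it suffices to show that
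\[
Y_k=\{u_1^d+\dots+u_k^d=0\}\subset(\C^*)^k
\]
is good. Let~$\mathcal C$ be the projective Fermat curve of degree~$d$. We show by induction on~$k$ that $Y_k\times\mathcal C^j$ is good for all $j\geqslant0$.

The group $\mu_d^2$ acts on $H^1(\mathcal C)$ with one-dimensional eigenspaces, so the Jacobian~$J$ of~$\mathcal C$ has complex multiplication. The map $H^*(J^j)\to H^*(\mathcal C^j)$ is onto, so~$\mathcal C^j$ is good by Theorem~\ref{thm:HC}(i). This settles $k\leqslant2$, since~$Y_0$ is a point, $Y_1$ is empty, and~$Y_2$ consists of~$d$ copies of~$\C^*$.

For $k\geqslant3$ the closed subset $\{u_{k-1}^d+u_k^d=0\}$ of~$Y_k$ is $Y_{k-2}\times Y_2$. Its complement has the unramified cover $Y_{k-1}\times\{a^d+b^d=1,\ ab\neq0\}$, via
\[
(u_1,\dots,u_{k-2},v;\,a,b)\longmapsto(u_1,\dots,u_{k-2},va,vb)\,.
\]
The second factor is open in~$\mathcal C$, so Lemma~\ref{lem:good} completes the induction.
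\end{proof}

\subsection{Classification theorem}

An \textsl{invertible polynomial} is a sum, in disjoint sets of variables, of chains $x_1^{e_1}x_2+\dots+x_{l-1}^{e_{l-1}}x_l+x_l^{e_l}$ and loops $x_1^{e_1}x_2+\dots+x_l^{e_l}x_1$, with all $e_i\geqslant2$. We can now collect the results of this section.

\begin{theorem}\label{thm:main}
Let~$V$ and~$W$ be potentials in~$m$ and~$n$ variables, and assume one of the following:
\begin{enumerate}
\item the coranks of~$V$ and~$W$ add up to at most~4;
\item both are quasi-homogeneous, of corank at most~4 and with $\chat\leqslant2$;
\item both are invertible polynomials;
\item both are quasi-homogeneous, and the Hodge conjecture holds.
\end{enumerate}
Then $V\sim W$ if and only if $m\equiv n\bmod2$ and $T_V\cong T_W$.

Moreover, any two orbifold equivalent quasi-homogeneous potentials are connected by a graded matrix factorisation with nonzero quantum dimensions.
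\end{theorem}

\begin{proof}
By Theorem~\ref{thm:necessary} and Proposition~\ref{prop:converse}, we only need that $V-W$ has enough factorisations when $m+n$ is even; all four hypotheses are symmetric in~$V$ and~$W$. In case~(i) this is Proposition~\ref{prop:lefschetz}, which also covers $m+n=2$ in the other cases.

In case~(ii), the graded splitting lemma lets us add or remove squares until both potentials have four variables. This preserves central charges, and the total number of variables changes by an even amount. Now use Lemma~\ref{lem:stable} and Propositions~\ref{prop:goodenough} and~\ref{prop:four}. Case~(iii) follows from Propositions~\ref{prop:goodenough} and~\ref{prop:monomial}, and case~(iv) from Proposition~\ref{prop:goodenough}.

For $m+n\geqslant4$ the last statement follows from Lemmas~\ref{lem:cycles}(ii) and~\ref{lem:chern}. For $m=n=1$ the two monomials have the same central charge, hence the same exponent, and a rescaled unit defect will do.
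\end{proof}

The corank of a quasi-homogeneous potential is at most $3\chat$ \cite{KS}. So case~(ii) includes all quasi-homogeneous potentials with $\chat<5/3$.

\begin{remark}\label{rem:exact}
Let $V,W$ be quasi-homogeneous with $m+n=2p\geqslant4$. For a graded module~$\cM$ the class $\gamma(\cM)$ is a localised Chern character, and hence algebraic \cite[Sect.\,18.1]{Fu}. With Lemma~\ref{lem:cycles} we see that the~$\xi_X$ span exactly the classes of $p$-dimensional algebraic cycles on $\{V=W\}$. By Proposition~\ref{prop:onesided} we obtain an unconditional criterion: $V\sim W$ if and only if some $p$-dimensional subvariety $Z\subset\{V=W\}$ induces a dominant morphism $\phi_{[Z]}:P_W\to P_V$. Removing the assumption in case~(iv) therefore amounts to showing that some dominant Hodge class is algebraic whenever one exists.
\end{remark}

\section{Examples of orbifold equivalences}\label{sec:examples}

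We compute the principal summand for two families, invertible polynomials and Calabi-Yau hypersurfaces, and end with what remains open.

\subsection{Invertible polynomials}

Write an invertible polynomial as $W=\sum_iu_i$ with $u_i=\prod_jx_j^{E_{ij}}$, and define the row vector $r=(1,\dots,1)E^{-1}$. Its entries are the weights of the Berglund-H\"ubsch transpose of~$W$, and they lie in $(0,\frac12]$. For~$k$ coprime to their denominators we set
\be
\sigma_W(k)=\sum_{i=1}^n\Big(\{kr_i\}-\frac12\Big)\,,
\ee
where $\{-\}$ is the fractional part. Sums of this kind govern Hodge classes on Fermat varieties and algebraic relations between values of the Gamma function \cite{KO}.

\begin{theorem}\label{thm:invertible}
Let $V,W$ be invertible polynomials, and let~$D$ be a common denominator of their vectors~$r$. Then $V\sim W$ if and only if $m\equiv n\bmod2$ and
\be
\sigma_V(k)=\sigma_W(k)\quad\text{for all }k\in(\Z/D)^\times\,.
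\ee
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}(iii) we have to show that $T_V\cong T_W$ if and only if $\sigma_V=\sigma_W$. We first determine~$T_W$.

The group~$G$ of diagonal symmetries of~$W$ acts on~$P_W$. Call $\rho\in\Q^n$ \textsl{admissible} if $\rho E$ has positive integer entries, and in this case put $\omega_\rho=x^{\rho E}\rd x/(x_1\cdots x_n)$. This form has degree $\sum_i\rho_i$, and its $G$-character is given by $\rho\bmod\Z^n$. We have $\omega_r=\rd x$, whose character we call~$\chi$. The order of~$\chi$ is the least common denominator~$D_W$ of the~$r_i$.

Let~$\eta$ be the contraction of~$\omega_\rho$ with the vector field $\sum_j(E^{-1})_{ji}\,x_j\partial_j$. Then $\rd W\wedge\eta=u_i\omega_\rho$ and $\rd\eta=\rho_i\omega_\rho$, so that
\be\label{eq:recursion}
\Pi(u_i\omega_\rho)=\rho_i\,z\,\Pi(\omega_\rho)\,.
\ee
Multiplication by~$u_i$ raises~$\rho_i$ by~1. Let $k\in(\Z/D)^\times$. If $\rho\equiv kr$, no~$\rho_i$ is an integer. So by~\eqref{eq:recursion} all $\Pi(\omega_\rho)$ with $\rho\equiv kr$ agree up to nonzero factors and powers of~$z$. Hence the $\chi^k$-eigenspace $H_k\subset H_W\otimes\C$ has dimension at most one. The~$H_k$ are Galois conjugates of $H_1\neq0$, so each is a line, and none of these $\Pi(\omega_\rho)$ vanishes.

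The $\chi^k$-part of~$L_W$ is therefore $Rz^{a(k)}H_k$, where $a(k)+n/2$ is the degree of the one-dimensional $\chi^k$-part of~$\Omega_W$. The vector $\rho=(\{kr_i\})_i$ is admissible, so $a(k)\leqslant\sigma_W(k)$. The residue pairing is $G$-invariant and pairs the degrees~$\alpha$ and $n-\alpha$. Thus
\[
a(k)+a(-k)=0=\sigma_W(k)+\sigma_W(-k)\,,
\]
and we conclude that $a(k)=\sigma_W(k)$.

The sum of the distinct lines~$H_k$ is defined over~$\Q$, and it is a summand of~$P_W$. In any decomposition of this summand, the piece containing an element of order~$a_W$ contains~$H_1$, and hence all its conjugates. So this summand is~$T_W$. It is a one-dimensional vector space over the field $K_W=\Q(\mathrm e^{2\pi\mathrm i/D_W})$. Since $L_W/L_W^+$ is a line, $\sigma_W(k)=\sigma_W(1)$ holds only if $k\equiv1\bmod D_W$.

An isomorphism $T_W\cong T_V$ matches the lines~$H_1$. Being rational, it matches all the~$H_k$, so $\sigma_V=\sigma_W$. Conversely, let $\sigma_V=\sigma_W$. Then the subgroups of $(\Z/D)^\times$ fixing~$K_V$ and~$K_W$ coincide, so $K_V=K_W$. Any isomorphism of the two one-dimensional vector spaces over this field matches the lines~$H_k$, and thus the lattices.
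\end{proof}

The ``only if'' part does not use Theorem~\ref{thm:HC}. By Theorem~\ref{thm:main}(ii), neither does the ``if'' part when $\chat<2$ and the coranks are at most~4.

\begin{example}
\begin{enumerate}
\item Take~$D$ even. Then $\sigma_W(k)\equiv-k\,\chat_W/2\bmod\Z$, and $|\sigma_W(k)|\leqslant\chat_W/2$. For $\chat_W<1$ the central charge therefore determines~$\sigma_W$. This recovers the ADE classification of \cite{CR,CRCR}.

\item The bimodal singularities $\mathrm W_{17}=x^4+xy^5+w^2$ and $\mathrm Q_{17}=x^3+xy^5+yw^2$ have $r=(\frac15,\frac15,\frac12)$ and $r=(\frac3{10},\frac1{10},\frac12)$. For $k=1,3,7,9$ both give $\sigma=-\frac35,\frac15,-\frac15,\frac35$. Hence $\mathrm W_{17}\sim\mathrm Q_{17}$, a case left open in \cite{RW}.

\item The polynomials $x^3y+y^4$ and $x^3+xy^4$ are Berglund-H\"ubsch transposes of each other, both with $\chat=1$. They have $r=(\frac13,\frac16)$ and $r=(\frac14,\frac14)$, so $\sigma(5)$ equals~$\frac12$ and~$-\frac12$, respectively. They are not orbifold equivalent. Thus transposition, proposed as a source of equivalences in \cite[Sect.\,5.3]{RC}, does not always provide one.

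\item The Fermat quintic $\sum_ix_i^5$ and the loop $x_1^4x_2+\dots+x_5^4x_1$ both have $r=(\frac15,\dots,\frac15)$, so they are equivalent. The chain $x_1^4x_2+\dots+x_4^4x_5+x_5^5$ has $D_W=256$. Its field~$K_W$ is different, so it is equivalent to neither.
\end{enumerate}
\end{example}

\subsection{Calabi-Yau hypersurfaces}

Let~$W$ be homogeneous of degree~$n$ in $n\geqslant3$ variables, with smooth hypersurface $\mathcal X_W\subset\mathbb P^{n-1}$. Then $\chat_W=n-2$. The \textsl{transcendental Hodge structure} of~$\mathcal X_W$ is the smallest rational Hodge substructure of $H^{n-2}(\mathcal X_W)$ whose complexification contains $H^{n-2,0}$.

\begin{theorem}\label{thm:CY}
Let $V,W$ be two such potentials in~$n$ variables. If $V\sim W$, then the transcendental Hodge structures of $\mathcal X_V$ and~$\mathcal X_W$ are isomorphic. The converse holds for $n=3$ and $n=4$. In particular, two smooth plane cubics are orbifold equivalent if and only if they are isogenous.
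\end{theorem}

\begin{proof}
By~\eqref{eq:graded} and Theorem~\ref{thm:classical}(iv), $H_W^{\mathrm{inv}}$ is a summand of~$P_W$ with lattice $\sum_kRz^{k-n/2}\,\mathsf F^{n-k}$. This lattice contains $\Pi(\rd x)$, since $\rd x$ has degree~1. A rational map between two such summands preserves the lattices if and only if it preserves the Hodge filtrations.

As a Hodge structure, $H_W^{\mathrm{inv}}$ is $H^{n-2}_{\mathrm{prim}}(\mathcal X_W)(-1)$, and the line~$\cF_1$ corresponds to $H^{n-2,0}$. By semisimplicity, $T_W$ is the simple summand containing this line, which is the transcendental Hodge structure. Now apply Theorems~\ref{thm:necessary} and~\ref{thm:main}(ii). For $n=3$ the transcendental Hodge structure is $H^1(\mathcal X_W;\Q)$, which determines the curve up to isogeny.
\end{proof}

The statement on cubics was expected in \cite[Sect.\,1.1]{CRCR} by analogy with conformal field theory, and its proof does not use Theorem~\ref{thm:HC}.

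\medskip

Two parts of~\eqref{eq:main} remain open. For quasi-homogeneous potentials outside cases~(i)--(iii) of Theorem~\ref{thm:main}, for instance for two arbitrary quintics, we have the implication ``$\Leftarrow$'' only under the Hodge conjecture. For potentials that are not quasi-homogeneous and whose coranks add up to more than~4, it would suffice to extend Proposition~\ref{prop:lefschetz} to higher codimension. We do not know whether such an extension follows from the Hodge conjecture. Finally, our defects come from syzygies of cycles whose existence is guaranteed by Hodge theory, so we obtain no bound on their rank. It would be interesting to find one, and to compute the algebras $X^\dagger\otimes X$ for the new equivalences.

\begin{thebibliography}{JKSY}
\small

\bibitem[AGV]{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade and A.~N.~Varchenko, \textsl{Singularities of Differentiable Maps, Vol.~II}, Birkh\"auser, 1988.

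\bibitem[AH]{AH} M.~F.~Atiyah and F.~Hirzebruch, \textsl{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962).

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero and L.~Katzarkov, \textsl{A category of kernels for equivariant factorizations and its implications for Hodge theory}, arXiv:1105.3177.

\bibitem[BS]{BS} S.~Bloch and V.~Srinivas, \textsl{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[BvS]{BvS} R.-O.~Buchweitz and D.~van Straten, \textsl{An index theorem for modules on a hypersurface singularity}, arXiv:1103.5574.

\bibitem[BW]{BW} M.~K.~Brown and M.~E.~Walker, \textsl{The Hodge structure on the singularity category of a complex hypersurface}, arXiv:2407.09988.

\bibitem[CM]{CM} N.~Carqueville and D.~Murfet, \textsl{Adjunctions and defects in Landau-Ginzburg models}, arXiv:1208.1481.

\bibitem[CR]{CR} N.~Carqueville and I.~Runkel, \textsl{Orbifold completion of defect bicategories}, arXiv:1210.6363.

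\bibitem[CRCR]{CRCR} N.~Carqueville, A.~Ros Camacho and I.~Runkel, \textsl{Orbifold equivalent potentials}, arXiv:1311.3354.

\bibitem[De]{De} P.~Deligne, \textsl{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Dy]{Dy} T.~Dyckerhoff, \textsl{Compact generators in categories of matrix factorizations}, Duke Math. J. \textbf{159} (2011).

\bibitem[Ef]{Ef} A.~I.~Efimov, \textsl{Cyclic homology of categories of matrix factorizations}, arXiv:1212.2859.

\bibitem[Ei]{Ei} D.~Eisenbud, \textsl{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

\bibitem[FG]{FG} J.~Frisch and J.~Guenot, \textsl{Prolongement de faisceaux analytiques coh\'erents}, Invent. Math. \textbf{7} (1969).

\bibitem[Fu]{Fu} W.~Fulton, \textsl{Intersection Theory}, Springer, 1984.

\bibitem[Io]{Io} A.~Ionov, \textsl{McKay correspondence and orbifold equivalence}, arXiv:2202.12135.

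\bibitem[Ja]{Ja} U.~Jannsen, \textsl{Mixed Motives and Algebraic K-Theory}, Lecture Notes in Math. \textbf{1400}, Springer, 1990.

\bibitem[JKSY]{JKSY} S.-J.~Jung, I.-K.~Kim, M.~Saito and Y.~Yoon, \textsl{Hodge ideals and spectrum of isolated hypersurface singularities}, arXiv:1904.02453.

\bibitem[Kn]{Kn} H.~Kn\"orrer, \textsl{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987).

\bibitem[KO]{KO} N.~Koblitz and A.~Ogus, \textsl{Algebraicity of some products of values of the $\Gamma$ function}, appendix to an article of P.~Deligne, Proc. Sympos. Pure Math. \textbf{33}, Part~2 (1979).

\bibitem[KS]{KS} M.~Kreuzer and H.~Skarke, \textsl{On the classification of quasihomogeneous functions}, Comm. Math. Phys. \textbf{150} (1992).

\bibitem[Mi]{Mi} J.~S.~Milne, \textsl{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.

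\bibitem[NRC]{NRC} R.~Newton and A.~Ros Camacho, \textsl{Strangely dual orbifold equivalence I}, arXiv:1509.08069.

\bibitem[OA1]{OA1} OpenAI, \textsl{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \textsl{The rational Hodge conjecture for products of K3 surfaces}, preprint, 2026, github.com/openai/math.

\bibitem[PV]{PV} A.~Polishchuk and A.~Vaintrob, \textsl{Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations}, arXiv:1002.2116.

\bibitem[RC]{RC} A.~Ros Camacho, \textsl{Matrix factorizations and the Landau-Ginzburg/conformal field theory correspondence}, arXiv:1507.06494.

\bibitem[RW]{RW} A.~Recknagel and P.~Weinreb, \textsl{Orbifold equivalence: structure and new examples}, arXiv:1708.08359.

\bibitem[Sa]{SaM} M.~Saito, \textsl{Period mapping via Brieskorn modules}, Bull. Soc. Math. France \textbf{119} (1991).

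\bibitem[Sh]{Sh} D.~Shklyarov, \textsl{Matrix factorizations and higher residue pairings}, Adv. Math. \textbf{292} (2016).

\bibitem[SK]{SK} T.~Shioda and T.~Katsura, \textsl{On Fermat varieties}, T\^ohoku Math. J. \textbf{31} (1979).

\bibitem[SS]{SS} J.~Scherk and J.~H.~M.~Steenbrink, \textsl{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. \textbf{271} (1985).

\bibitem[St]{St} J.~H.~M.~Steenbrink, \textsl{Intersection form for quasi-homogeneous singularities}, Compositio Math. \textbf{34} (1977).

\bibitem[Zh]{Zh} Q.~Zhang, \textsl{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
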